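# Symplectic complete intersection singularities are nilpotent Slodowy slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a symplectic singularity is a local complete intersection if and only if, up to a smooth factor, it is a Slodowy slice in the nilpotent cone of a semisimple Lie algebra. This extends the Brieskorn–Slodowy description of Du Val singularities to all dimensions. As a consequence we classify symplectic hypersurface singularities, answering a question of Lehn, Namikawa, Sorger and van Straten.

## 1. Introduction

A *symplectic variety* is a normal complex variety with rational Gorenstein singularities and a symplectic form $\omega$ on its smooth locus [Be]. It is *conical* if it is the spectrum of a positively graded ring $R$ and $\omega$ is homogeneous. We call a conical symplectic variety *pointed* if its vertex is a symplectic leaf.

Let $\mathfrak g$ be a semisimple Lie algebra with nilpotent cone $\mathcal N$, and let $S_e$ be the Slodowy slice at $e\in\mathcal N$. Then
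$$X(\mathfrak g,e)=S_e\cap\mathcal N$$
is a pointed conical symplectic variety and a complete intersection. The following was known about the converse.

* In dimension two, every symplectic singularity is Du Val, and hence is of this form (Brieskorn, Slodowy [Sl]).
* Namikawa [N3] proved that a singular complete intersection of polynomials homogeneous for the *standard* grading, with homogeneous $\omega$, is a full nilpotent cone. In [N5] he characterized normal nilpotent orbit closures and finite covers of orbit closures. In these theorems $\mathfrak g$ is the space of functions of the same weight as $\omega$. A general slice may have no such functions.
* Lehn, Namikawa and Sorger [LNS] found symplectic hypersurfaces of dimensions four and six among the slices. The four-dimensional ones are
$$X_m=X(\mathfrak{sp}_{2m},[2m-2,1,1])=\{xv^2+huv-yu^2+(h^2+4xy)^m=0\},\qquad m\ge2.$$
The six-dimensional one is the slice $\widehat X$ at the minimal orbit of $G_2$. Lehn, Namikawa, Sorger and van Straten [LNSvS] asked whether these and the Du Val surfaces are the only pointed conical symplectic hypersurfaces. Yamagishi [Ya] proved this in dimension four.

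We prove the converse in general.

**Theorem A.** *A germ of a symplectic variety is a complete intersection if and only if it is analytically isomorphic to $(X(\mathfrak g,e),e)\times(\mathbb C^{2k},0)$ for some $\mathfrak g$, $e$ and $k$.*

**Corollary B.** *Up to a smooth factor, the symplectic hypersurface singularities are exactly the Du Val singularities, the fourfolds $X_m$ and the sixfold $\widehat X$.*

Xu and Zhuang [XZ] show that a germ has at most one symplectic form up to isomorphism, and that formally isomorphic conical symplectic varieties are algebraically isomorphic. So the isomorphism in Theorem A can be chosen symplectic, and every conical symplectic complete intersection is isomorphic as a variety to some $X(\mathfrak g,e)\times\mathbb C^{2k}$.

To my knowledge, Theorem A was open in all dimensions at least four, and Corollary B in all dimensions at least six. The proof uses one recent preprint, the proof of Kaledin's conjecture in [XZ], through Lemma 1.

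**Method.** We recover $\mathfrak g$ from birational geometry. In §§2–4 we show that the singularity has a symplectic resolution whose elementary contractions each collapse a smooth $\mathbb P^1$-bundle. These bundles define a root system. This step is inspired by the characterization of flag manifolds in [OSWW] and by Broer's vanishing arguments [Br].

The Donagi–Gaitsgory description of regular Higgs bundles then gives a map from a large open subset of the universal Poisson deformation to the stack $[\mathfrak g/G]$. In §§5–6 we show that this map extends everywhere and is smooth.

## 2. Set-up

A symplectic variety has finitely many leaves, namely the components of the strata of its singular stratification. The normalization of a leaf closure is symplectic, and crepant resolutions are semismall [Ka]. Along a leaf of codimension two the variety is the product of a Du Val singularity and a smooth germ. The singular locus of a symplectic local complete intersection (lci) has pure codimension two [Be, Proposition 1.4].

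### Cones

We use the following from [XZ, Theorems 1.1, 1.2 and 1.6]. Every symplectic germ is analytically conical. On a conical symplectic variety, the valuation minimizing the normalized volume at the vertex, which is unique up to scale, is given by a real grading $\xi$. The initial term of $\omega$ for this grading is symplectic.

**Lemma 1.** *Every symplectic germ is the product of a smooth germ and the germ of a pointed conical symplectic variety $\operatorname{Spec}R$. The form and a rational grading can be chosen so that $\omega$ has weight $2$ and every nonconstant homogeneous function has weight at least $2$.*

*Proof.* Start with a conical model. If it is not pointed, there are homogeneous $p,q$ with $\{p,q\}=1$. Their Hamiltonian fields commute, and are locally nilpotent because they have negative weight. Hence $R=\mathbb C[p,q]\otimes R'$, and we repeat with $R'$.

If it is pointed, use the grading $\xi$ and a homogeneous form, normalized to have weight $2$. A function of weight in $(0,2)$ would have a nonzero Hamiltonian field of negative weight that preserves the maximal ideal. Its exponential would fix the vertex and move the minimizer, contradicting uniqueness. The required conditions on $\xi$ define a rational polyhedron, so we may replace $\xi$ by a rational point. ∎

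### Poisson deformations

From now on, $X$ is a pointed conical lci symplectic variety of dimension $2n>0$. Let $\Sigma=\bigcup\Sigma_i$ be its singular locus, with irreducible components $\Sigma_i$. Let $\Sigma^\circ$ be the union of the leaves of codimension two.

Let $\pi:Y\to X$ be a projective $\mathbb Q$-factorial terminalization. By [N1], a general Poisson deformation of $X$ is a locally trivial deformation of $Y$. It is lci and smooth in codimension two, hence smooth. So $Y$ is smooth.

Put $\mathfrak h=H^2(Y,\mathbb C)$ and $\ell=\dim\mathfrak h$. The universal Poisson deformations of $Y$ and $X$ form a $\mathbb C^*$-equivariant square
$$\begin{array}{ccc}\mathcal Y&\longrightarrow&\mathcal X\\ \downarrow&&\ \downarrow p\\ \mathfrak h&\longrightarrow&B=\mathfrak h/W.\end{array}$$
Here $\mathcal X$ is an lci cone of dimension $N=2n+\ell$. We use the following facts [N1, N2, N4].

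* **(D1)** The map $\mathcal Y\to\mathfrak h$ is smooth and topologically trivial. The symplectic form of $Y_t$ has class $t$, and $Y_t\to X_t$ is a projective crepant resolution.
* **(D2)** $\operatorname{Pic}Y=H^2(Y,\mathbb Z)$ is a lattice. For each linear subspace $H\subset\mathfrak h$, the map $\operatorname{Pic}(\mathcal Y|_H)\to\operatorname{Pic}Y$ is bijective.
* **(D3)** Let $S_i$ be the Du Val singularity transverse to $\Sigma_i$, with minimal resolution $\widetilde S_i$. Monodromy along the leaf acts on its Dynkin diagram, and $\mathfrak h$ maps onto the invariants in $H^2(\widetilde S_i,\mathbb C)$. Formally at a point of the leaf, the square is the product of $\mathbb C^{2n-2}$ with the pull-back of Brieskorn's simultaneous resolution along this map. Moreover $W=\prod W_i$, where $W_i$ is the centralizer of the monodromy in the Weyl group of $S_i$.

A singular fibre $X_t$ is singular in codimension two, so the limit of its singular locus under $\mathbb C^*$ meets $\Sigma^\circ$. By (D3), singular fibres therefore lie only over the discriminant $\Delta\subset B$ of $W$.

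By semismallness, each exceptional prime divisor $F_\alpha\subset Y$ dominates some $\Sigma_i$. Let $C_\alpha\subset F_\alpha$ be a component of a general fibre. The matrix $(F_\alpha\cdot C_\beta)$ is invertible. We have $F_\alpha\cdot C_\alpha=-2$, with one possible exception. If $S_i$ has type $A_{2m}$, the monodromy is nontrivial, and $C_\alpha$ is one of the two middle curves, then $F_\alpha\cdot C_\alpha=-1$.

Put $H_\alpha=C_\alpha^\perp\subset\mathfrak h$.

**Lemma 2.** *The $F_\alpha$ form a basis of $\mathfrak h$, and the $C_\alpha$ span the extremal rays of $\overline{NE}(Y/X)$. The contraction $\pi_\alpha:Y\to Y_\alpha$ of the ray of $C_\alpha$ extends to a contraction $\mathcal Y\to\mathcal Y_\alpha$ over $\mathfrak h$. Analytically locally on $\mathcal Y_\alpha$, this family of contractions is trivial in the directions of $H_\alpha$. For general $t\in H_\alpha$ we have $(\mathcal Y_\alpha)_t=X_t$. In particular, $Y_\alpha$ is lci.*

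*Proof.* Since $\pi$ is crepant and birational, the cone of curves is rational polyhedral and nef line bundles are semiample. Let $Y\to Y'$ contract an extremal ray $\rho$, and put $H=\rho^\perp$. Sections of nef line bundles lift to $\mathcal Y$ by Kawamata–Viehweg vanishing. So the contraction extends to $\mathcal Y\to\mathcal Y'$, and $H$ is spanned by line bundles pulled back from $\mathcal Y'$.

For $v\in\mathfrak h$, the symplectic form identifies the Kodaira–Spencer class of $\partial_v$, up to a constant factor, with $c_1(v)\in H^1(\Omega^1_{\mathcal Y/\mathfrak h})$. Indeed, both come from $\mathbb H^2(\Omega^{\ge1}_{\mathcal Y/\mathfrak h})$. They have the same de Rham class by (D1), and this determines them because $H^1(\mathcal O_{\mathcal Y})=0$.

For $v\in H$ this class vanishes locally over $\mathcal Y'$. So $\partial_v$ lifts locally over $\mathcal Y'$, and the flows of the lifts give the asserted triviality.

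A complete curve $C\subset Y_t$ satisfies $t\cdot C=0$. For very general $t\in H$ it is therefore contracted in $\mathcal Y'$. Hence $\mathcal Y'_t=X_t$ for general $t\in H$, and $Y'$ is lci.

Since $Y'$ is singular, it is singular in codimension two, so $\rho$ contains some $C_\alpha$. The $C_\alpha$ are linearly independent, and the remaining claims follow. ∎

It follows that **an lci symplectic germ has a unique projective crepant resolution.** Any such resolution agrees in codimension one with the one constructed above. The transform of an ample class is positive on every $C_\alpha$, and so is ample.

### The module $\mathcal T$

Embed $\mathcal X$ in $B\times\mathbb A^a$ with $r$ equations, where $a-r=2n$. Then $\Omega_{\mathcal X/B}$ has projective dimension at most one and is locally free outside codimension three, so it is reflexive. The symplectic form gives
$$T_{\mathcal X/B}\cong\Omega_{\mathcal X/B},\qquad\text{so}\qquad\operatorname{pd}T_{\mathcal X/B}\le1.\tag{1}$$
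Consequently $\mathcal T=\operatorname{Ext}^1(\Omega_{\mathcal X/B},\mathcal O_{\mathcal X})$ has a resolution
$$0\to\mathcal O^r\to\mathcal O^a\to\mathcal O^a\to\mathcal O^r\to\mathcal T\to0 .$$
It is therefore Cohen–Macaulay of dimension $N-3$. Its restriction to $X_t$ is the module $T^1(X_t)$ of first-order deformations.

## 3. Rank one

**Proposition 3.** *If $n\ge2$, then $\ell\ge2$.*

*Proof.* Suppose $\ell=1$, and use the form and grading of Lemma 1. Then $\Sigma$ is irreducible, of transversal type $A_1$, or of type $A_2$ with nontrivial monodromy. The coordinate $\lambda$ on $B$ has weight $4$. Let $\kappa\in\mathcal T$ be the Kodaira–Spencer class of $\partial_\lambda$; it has weight $-4$.

We claim that all weights of $\mathcal T$ exceed $-6$. Since $\mathcal T$ is Cohen–Macaulay with support $\Sigma$, it suffices to consider sections over $\Sigma^\circ$. Functions on $\Sigma^\circ$ extend to the normalization of $\Sigma$. So they have nonnegative weight, and those of weight zero are constant.

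In type $A_1$ we have $\mathcal T|_{\Sigma^\circ}=\mathcal O_{\Sigma^\circ}\kappa$, which proves the claim.

In type $A_2$ the family is locally $uv=z^3-\lambda z$. Thus $\mathcal T$ is locally $\mathcal O_{\Sigma^\circ}[z]/(z^3)$, with $\kappa=\pm z$. The conormal sheaf $\langle u,v,z\rangle$ of $\Sigma^\circ$ in $X$ is a bundle of Lie algebras with derived algebra $\langle u,v\rangle$. Let $L$ be its abelianization. Then $\mathcal T$ is filtered along $\Sigma^\circ$ with quotients
$$\kappa L^{-1},\qquad\kappa\,\mathcal O_{\Sigma^\circ},\qquad\kappa L.$$

The Killing form trivializes $L^2$ and has weight $-4$. So a nonzero homogeneous section of $L^j$ has weight at least $2j$. Equality for $j=-1$ would give a section $\zeta$ of $L$ with constant nonzero Killing norm. The eigenvalues of $\operatorname{ad}\zeta$ would then distinguish the lines $\langle u\rangle$ and $\langle v\rangle$ globally. These lines correspond to the two exceptional curves, so this contradicts the monodromy. The claim follows.

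The weights of the minimal generators of $\mathcal T$ are the negatives of the weights of the minimal equations of $X$. So the equations have weight less than $6$. All variables have weight at least $2$, and hence $X\subset\mathbb A^{2n+r}$ is a complete intersection of $r$ quadrics.

Now use the standard grading, in which all variables have degree one. The form $\omega^n$ is a constant multiple of the residue form, which has degree $2n-r$.

The homogeneous components of $\omega$ have degree at least $1$. Indeed, they extend to an equivariant resolution, and a resolution of the klt Fano variety $\operatorname{Proj}\mathbb C[X]$ has no nonzero $2$-forms. Therefore $2n-r\ge n$.

The components of the Poisson bivector $\Theta$ have degree at least $-1$, because $X$ is pointed. Since $\Theta^n$ has degree $r-2n$, we get $2n-r\le n$.

So $r=n$ and $\Theta^n=\Theta_{-1}^n$. The lowest component $\Theta_{-1}$ is thus a homogeneous Poisson structure that is nondegenerate on $X_{\rm reg}$. By [N3], $X$ is a nilpotent cone. Its rank is $\ell=1$, so $n=1$, a contradiction. ∎

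## 4. The elementary contractions

We prove Theorem A by induction. We order the pointed cones first by dimension, and then lexicographically by the numbers of irreducible components of $\pi^{-1}(0)$ of dimensions $n,n-1,\dots,0$. The case $n=1$ is classical, so assume $n\ge2$. Then $\ell\ge2$.

The induction hypothesis applies at every point of $X\setminus0$. It also applies at every point $y\in Y_\alpha$. Indeed, either $y$ lies on a leaf of positive dimension, or $\pi_\alpha^{-1}(y)$ is a proper closed subset of $\pi^{-1}(0)$.

All these germs are therefore products of a smooth germ and singular slices for *simple* Lie algebras. By uniqueness, $Y$ is locally the product of the corresponding Springer resolutions. We need two facts about a simple Lie algebra.

* The singular locus of $\mathcal N$, which is the closure of the subregular orbit, is normal [Br].
* The exceptional divisors of the Springer resolution are vector subbundles of the cotangent bundle of the flag variety. They are smooth, and any two meet transversally in an irreducible variety.

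This section proves the following.

**Proposition 4.** *For every $\alpha$, the divisor $F_\alpha$ is smooth and $F_\alpha\cdot C_\alpha=-2$. Every singular germ of $Y_\alpha$ is $A_1\times\mathbb C^{2n-2}$.*

### Step 1: the root system

Consider a leaf of $Y_\alpha$ of codimension $2k$ over which $\pi_\alpha$ has $k$-dimensional fibres. Let $Z$ be the normalization of its closure. Semismallness of $\pi$ shows that $Z\to X$ is generically finite. So $Z\to\operatorname{Spec}H^0(\mathcal O_Z)$ is a crepant birational map onto a cone with canonical singularities.

Such singularities are rational, and resolving them does not change the fundamental group [Ta]. Hence
$$\pi_1(Z)=1,\qquad H^{>0}(Z,\mathcal O)=0,\qquad H^0(Z,\mathcal O)^{\mathbb C^*}=\mathbb C.\tag2$$

Suppose $F_\alpha\cdot C_\alpha=-1$. The only codimension two leaf of $Y_\alpha$ then has type $A_2$, so every local singular factor of $Y_\alpha$ comes from $\mathfrak{sl}_3$. A point of the corresponding $Z$ is a point of $Y_\alpha$ together with a choice of singular factor. That factor has two exceptional divisors, and choosing one of them defines an étale double cover of $Z$. The cover is connected because $F_\alpha$ is irreducible. This contradicts (2).

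So $F_\alpha\cdot C_\alpha=-2$ always. The classes $\alpha:=-[F_\alpha]$ and $\alpha^\vee:=[C_\alpha]$ are the simple roots and coroots of a root system with Weyl group $W$. It has one irreducible factor for each $\Sigma_i$. That factor has the type of $S_i$ if the monodromy is trivial, and type $B$, $C$, $F_4$ or $G_2$ otherwise.

We call all roots of a simply laced factor short. Then $\alpha$ is short exactly when $F_\alpha\to\Sigma_i$ has irreducible general fibre.

Write $\mathcal O(\mu)$ for the line bundle, on $Y$ or on $\mathcal Y$, of an element $\mu$ of the root lattice. If $\mu$ is dominant, this bundle is nef and has no higher cohomology.

In each case the basic invariant of top degree for the Weyl group of $S_i$ restricts to a basic invariant of $W_i$ [Sl, §8]. By (D3), $\mathcal X$ is smooth along $\Sigma^\circ$, and a single Kodaira–Spencer class $\kappa$ generates $\mathcal T$ at all points of $\Sigma^\circ$. The singular locus of $\mathcal X$ is a cone lying over $\Delta$, and its central fibre has dimension at most $2n-4$. Therefore
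$$\operatorname{codim}\operatorname{Sing}\mathcal X\ge5.\tag3$$

### Step 2: the crossings of $F_\alpha$

Now $Y_\alpha$ is locally a product of $A_1$ singularities and a smooth germ. So $F=F_\alpha$ is an irreducible normal crossing divisor. It remains to show that it does not cross itself.

Let $F^{(k)}$ be the normalization of the locus where at least $k$ branches meet, and let $f_k$ be its number of components. Each component maps to a variety $Z$ as in (2). Locally over $Z$, it is the product of $(\mathbb P^1)^k$ with a resolution. By (2), the $k$ branches can be ordered globally, and $H^{>0}(F^{(k)},\mathcal O)=0$. Thus we have a resolution
$$0\to\mathcal O_F\to\mathcal O_{F^{(1)}}\to\mathcal O_{F^{(2)}}\to\cdots,$$
and $H^*(F,\mathcal O)^{\mathbb C^*}$ is computed by a complex
$$\mathbb C\xrightarrow{0}\mathbb C^{f_2}\to\mathbb C^{f_3}\to\cdots.$$
Since $H^1(F,\mathcal O)=H^2(Y,\mathcal O(\alpha))$, we obtain
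$$H^2(Y,\mathcal O(\alpha))=0\ \Longrightarrow\ f_2\le f_3.\tag4$$

Twisting the resolution by a line bundle of degree $-1$ on the lines gives
$$\langle\mu,\alpha^\vee\rangle=-1\ \Longrightarrow\ H^*(Y,\mathcal O(\mu+\alpha))\cong H^*(Y,\mathcal O(\mu)).\tag5$$

The weight filtration of $K_Y(F)=\mathcal O(-\alpha)$ has quotients $K_{F^{(k)}}$ for $k\ge0$, where $F^{(0)}=Y$. On each component, $K_{F^{(k)}}$ has derived direct image $\mathcal O_Z[-k]$. Hence
$$F_\alpha\text{ is smooth}\iff H^2(Y,\mathcal O(-\alpha))=0.\tag6$$

Finally, a nondominant short positive root $\gamma$ satisfies $\langle\gamma,\beta^\vee\rangle=-1$ for some simple root $\beta$. Descending induction on height, using (5), gives
$$H^{>0}(Y,\mathcal O(\gamma))=0\quad\text{for every short positive root }\gamma.\tag7$$

### Step 3: if $n\ge3$, each $\Sigma_i$ is unibranch away from the vertex

The argument is in the style of the Fulton–Hansen connectedness theorem.

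Let $A=\operatorname{End}(\mathcal T)$, a finite graded $\mathbb C[\mathcal X]$-algebra. Near the vertex, the cokernel of
$$A\to\mathcal T,\qquad a\mapsto a\kappa,$$
has support of dimension at most $(2n-4)+(\ell-1)=N-5$. In particular $\mathcal T$ is generically cyclic, so $A$ is commutative. Both modules satisfy Serre's condition $S_2$, so the map is an isomorphism near the vertex. Thus $A$ is Cohen–Macaulay of dimension $N-3$ and has projective dimension three.

We first describe $\operatorname{Spec}A$ locally.

> $(*)$ Suppose $(X_t,x)$ is a product whose singular factors each have normal irreducible singular locus. Then, over a neighbourhood of $x$, the fibre $\operatorname{Spec}A_t$ is homeomorphic to the normalization of $\operatorname{Sing}X_t$.

To see this, scale $x$ close to the vertex. The fibre has pure dimension $2n-2$. Its ring is isomorphic as a module to $T^1(X_t)$, which is generically cyclic. So the fibre maps generically one-to-one onto $\operatorname{Sing}X_t$. Moreover, $T^1(X_t)$ is a direct sum with one summand for each singular factor. Modulo sections with lower-dimensional support, the components of $1$ are idempotents that separate the branches. This proves $(*)$.

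Let $\mathcal C$ be a connected component of $\operatorname{Spec}A$, and put $\mathcal S=\mathcal C\times_{\mathcal X}\mathcal C$. Both are cones with a single vertex. By Lemma 2 and $(*)$, over a dense open subset of $\Delta$ the space $\mathcal S$ is locally irreducible, and its fibres have dimension at least $2n-4$ at every point.

The complex $K=\mathcal O_{\mathcal C}\otimes^{\mathbf L}_{\mathcal X}\mathcal O_{\mathcal C}$ has a free resolution in degrees $[-6,0]$. Since $\mathcal X$ is Cohen–Macaulay,
$$H^j_V(K)=0\quad\text{for closed }V\subset\mathcal X\text{ and }j<\operatorname{codim}V-6.$$
Wherever $\mathcal S$ decomposes into disjoint closed pieces, $K$ splits accordingly.

Apply the vanishing with $j=0$, after henselizing at the image of a generic point of $\mathcal S$. It shows that every component of $\mathcal S$ has dimension at least $N-6$.

Next, suppose the components can be divided into two nonempty groups $\mathcal S_1,\mathcal S_2$ that meet in dimension at most $N-8$. Let $V$ be the image of their intersection. Outside $V$, the unit section of $K$ splits as $e_1+e_2$. Since $H^1_V(K)=0$, the section $e_1$ extends to an element of $H^0(K)=\mathbb C[\mathcal S]$. This function equals $1$ on $\mathcal S_1$ and $0$ on $\mathcal S_2$, which is impossible at the vertex.

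So any two components are joined by a chain whose consecutive members meet in dimension at least $N-7\ge\ell-1$. By local irreducibility, these intersections do not dominate a component of $\Delta$. Their fibres over $0\in B$ therefore have positive dimension.

Each component of $\mathcal S$ has relative dimension at least $2n-4\ge2$ over its image in $B$. This was noted above if the image is a component of $\Delta$. Otherwise it follows from $(N-6)-(\ell-2)=2n-4$. By Grothendieck's connectedness theorem, the central fibre of each component stays connected when the vertex is removed.

Hence $\mathcal S_0\setminus\{0\}$ is connected. By $(*)$ and the induction hypothesis, the diagonal is open and closed in it. So $\mathcal C_0\to X$ is injective. Each $\Sigma_i$ is covered by a single $\mathcal C$, and $(*)$ now shows that $\Sigma_i$ has only one branch at every nonzero point.

### Step 4: short roots

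Let $\alpha$ be short. If $n=2$, then $f_3=0$, and so $f_2=0$ by (4) and (7).

Let $n\ge3$. A nonempty double locus of $F_\alpha$ has dimension $2n-2>n\ge\dim\pi^{-1}(0)$. So it has a point over some $x\ne0$. Over a neighbourhood of $x$, the divisor $F_\alpha$ is a union of smooth Springer divisors, each dominating the unique branch of $\Sigma_i$. There is only one of them, because the general fibre is irreducible. Hence $F_\alpha$ is smooth.

For short $\beta$, the divisor $F_\beta$ is now a $\mathbb P^1$-bundle over a smooth symplectic variety $Z_\beta$. Its relative canonical bundle is $\mathcal O(-\beta)$.

### Step 5: long roots

We first claim that $H^{\ge2}(Y,\mathcal O(\gamma))=0$ for every long positive root $\gamma$. Use descending induction on height. If $\gamma$ is not dominant, choose a simple $\beta$ with $\langle\gamma,\beta^\vee\rangle=-m<0$. If $m=1$, apply (5).

If $m\in\{2,3\}$, then $\beta$ and $\delta=\gamma+(m-1)\beta$ are short. By (7) and the induction hypothesis for $\delta+\beta$, we have $H^{\ge1}(F_\beta,\mathcal O(\delta))=0$. Relative duality for the $\mathbb P^1$-bundle gives
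$$H^i(F_\beta,\mathcal O(\gamma))\cong H^{i-1}(F_\beta,\mathcal O(\delta)).$$
The sheaf $\mathcal O(\gamma)/\mathcal O(\gamma+m\beta)$ is filtered by these two sheaves and, if $m=3$, one further sheaf of degree $-1$ on the lines. The claim follows.

By (4), $f_2\le f_3$ for every long simple root. This settles $n=2$, so assume $n\ge3$.

If $\alpha,\alpha'$ are adjacent long simple roots, then (5) identifies the cohomology of $\mathcal O(-\alpha)$, $\mathcal O(-\alpha-\alpha')$ and $\mathcal O(-\alpha')$. By (6), it suffices to treat a long $\alpha$ adjacent to a short $\beta$. Then
$$F_\beta\cdot C_\alpha=1,\qquad d:=F_\alpha\cdot C_\beta\in\{2,3\}.$$

Let $\nu:F^{(1)}\to Y$ be the normalization of $F_\alpha$, and put $\Xi=\nu^{-1}(F_\beta)$. No component of $\Xi$ lies over the vertex, for dimension reasons. Over $X\setminus0$, the variety $\Xi$ is locally a disjoint union of intersections of two Springer divisors. By Step 3, these two divisors already meet over the subregular orbit. So $\Xi$ is smooth over $X\setminus0$, each of its components dominates $Z_\beta$, and $\Xi\to Z_\beta$ has degree $d$.

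By Stein factorization, every fibre $\nu^{-1}(C)$ of this map, where $C$ is a $\beta$-line, has at most $d$ connected components. Since $\nu$ is finite and unramified, each component is a point or a copy of $C$. So at most $d$ branches of $F_\alpha$ pass through any point of $F_\beta$.

The divisor $F_\beta$ meets every positive-dimensional fibre $(\mathbb P^1)^k$ of $\pi_\alpha$. Hence $f_{d+1}=0$. If $d=2$, then $f_2\le f_3=0$, as required.

### Step 6: type $G_2$

Let $d=3$, and put $D=\nu^{-1}(\operatorname{Sing}F_\alpha)$. This normal crossing divisor in $F^{(1)}$ has $2f_2$ components and no triple points. Its double locus has $3f_3$ components. As in Step 2, $H^1(D,\mathcal O)=0$ would give $3f_3\le2f_2\le2f_3$, and hence $f_2=0$. So it suffices to prove
$$H^2(F^{(1)},\mathcal O(-D))=0.$$

By adjunction, $\mathcal O(-D)=K_{F^{(1)}}(\alpha)$. The bundle $\mathcal O(-D-\Xi)$ has degree $-1$ on the rulings of $F^{(1)}$, so it is acyclic. The group in question is therefore $H^2(\Xi,\omega_\Xi(\alpha+\beta))$.

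We show that $\Xi$ has rational singularities. Locally, $F^{(1)}$ is the product of $\mathbb P^1$ with a smooth base, and $\Xi$ is given by $ax_0+bx_1=0$, where $a,b$ are functions on the base.

At a common zero of $a$ and $b$, the differentials $da$ and $db$ do not both vanish. Otherwise $F_\beta$ and a branch of $F_\alpha$ would be tangent along a whole $\alpha$-line. Their normal bundles have degrees $1$ and $-2$ on that line, so this is impossible.

Also, $\{a=b=0\}$ contains no divisor. Such a divisor could not lie over the vertex, for dimension reasons, and so it would make $\Xi$ singular over $X\setminus0$.

Thus $\Xi$ is locally smooth or of the form $uv=g$, where $g\not\equiv0$ is a function of the remaining coordinates. These singularities are rational. It therefore suffices to prove $H^2(\Xi',K_{\Xi'}(\alpha+\beta))=0$ on a resolution $\Xi'$.

The root $\theta=\alpha+2\beta$ is dominant and has degree one on $\beta$-lines. The direct image of $\mathcal O(\theta)$ on $Z_\beta$ is thus a nef bundle of rank two. Its pull-back $\mathcal V$ to $\Xi'$ fits into an exact sequence
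$$0\to\mathcal O(\alpha+\beta)\to\mathcal V\to\mathcal O(\theta)\to0.$$
The map $\Xi'\to X$ is generically finite, so $H^1(K_{\Xi'}(\theta))=0$. It remains to show that $H^2(K_{\Xi'}\otimes\mathcal V)=0$.

For an ample bundle of rank two on a smooth variety projective over an affine variety, this is Le Potier's vanishing theorem. We reduce to that case by Kawamata's covering trick. After blowing up, $\Xi'$ carries an effective divisor $\sum c_j\Gamma_j$ with simple normal crossing support whose negative is ample. Take a smooth finite cover $h:\Xi''\to\Xi'$ with $h^*\Gamma_j=m\Gamma'_j$, where $m>\max c_j$. Then $h^*\mathcal V(-\sum c_j\Gamma'_j)$ is ample, and the trace makes $K_{\Xi'}$ a direct summand of $h_*K_{\Xi''}(-\sum c_j\Gamma'_j)$. The vanishing follows.

This proves Proposition 4. ∎

## 5. A filtration on the Lie algebra

Let $G$ be the adjoint group of the root system found in Step 1, with maximal torus $T$ and Lie algebra $\mathfrak g$. Identify $\mathfrak h$ with a Cartan subalgebra by the Killing form. The adjoint quotient is then a map $\chi:\mathfrak g\to B$. Let $\widetilde{\mathfrak g}\to\mathfrak g\times_B\mathfrak h$ be the Grothendieck–Springer resolution, with line bundles $\mathcal O(\lambda)$ that are nef for dominant $\lambda$.

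The next lemma is an analogue on $\mathfrak g$ of the filtrations that arise from Bezrukavnikov's quasi-exceptional set on $\mathcal N$ [Bez]. We give a direct proof.

**Lemma 5.** *For every representation $V$ of $G$, the module $V\otimes\mathbb C[\mathfrak g]$ has a finite equivariant filtration whose quotients are direct summands of modules $\Gamma(\widetilde{\mathfrak g},\mathcal O(\lambda))$ with $\lambda$ dominant.*

*Proof.* For dominant $\lambda$, let $Q$ be the parabolic subgroup for which $\mathcal O(\lambda)$ is ample on $G/Q$. Put
$$M_\lambda=\Gamma(G\times^Q\mathfrak q,\mathcal O(\lambda)),\qquad P_\lambda=V_\lambda\otimes\mathbb C[\mathfrak g],$$
where $V_\lambda$ is irreducible of highest weight $\lambda$. The higher cohomology of $\mathcal O(\lambda)$ vanishes by Kawamata–Viehweg. The module $M_\lambda$ is torsion free of rank $|W\lambda|$, and it is a summand of $\Gamma(\widetilde{\mathfrak g},\mathcal O(\lambda))$ by the trace map. Restriction to regular semisimple orbits shows that $V_\nu$ occurs in $M_\lambda$ only if $\nu\ge\lambda$.

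The Koszul resolution of $G\times^Q\mathfrak q$ in $G/Q\times\mathfrak g$ computes $\operatorname{Tor}_*(M_\lambda,\mathbb C)$ from the groups $H^*(G/Q,\Omega^j(\lambda))$. By Bott's theorem, a constituent $V_\nu$ of such a group satisfies
$$\nu+\rho=w\lambda+w(\rho-\sigma),$$
where $\rho$ is the half-sum of positive roots and $\sigma$ is a sum of $j$ distinct positive roots outside the Levi of $Q$. Since $\rho-\sigma$ is a weight of $V_\rho$, we get $\nu\le\lambda$. Equality forces $w\lambda=\lambda$ and $\sigma=\rho-w^{-1}\rho$, and hence $j=0$.

So $M_\lambda$ is the quotient of $P_\lambda$ by the images of all equivariant maps $P_\nu\to P_\lambda$ with $\nu<\lambda$.

List the dominant weights $\lambda_1,\lambda_2,\dots$ of $V$ in an increasing order compatible with dominance. Let $L_j\subset V\otimes\mathbb C[\mathfrak g]$ be the sum of the images of all equivariant maps from $P_{\lambda_1},\dots,P_{\lambda_j}$.

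Fix $\lambda=\lambda_j$, and let $\lambda^*$ be the dual weight. The equivariant maps $P_\lambda\to V\otimes\mathbb C[\mathfrak g]$, modulo those that factor through lower $P_\nu$, form the space $(V\otimes M_{\lambda^*})^G$. By flatness over $\mathfrak h/W_{\lambda^*}$ and the vanishing of higher cohomology, this is a free $\mathbb C[\mathfrak h]^{W_{\lambda^*}}$-module. Its rank, computed on a general fibre $G/T$, is the weight multiplicity $m_\lambda$ of $\lambda$ in $V$.

Multiplication by an element of $\mathbb C[\mathfrak h]^{W_{\lambda^*}}$ lifts to an endomorphism of the projective module $P_{\lambda^*}$, which is dual to $P_\lambda$. Hence $L_j/L_{j-1}$ is a quotient of $M_\lambda^{\oplus m_\lambda}$.

Finally, $\sum m_\lambda|W\lambda|=\dim V$. So all these surjections preserve rank. Their sources are torsion free, so they are isomorphisms. ∎

## 6. Proof of Theorem A

We construct a smooth morphism $\varphi:\mathcal X\to[\mathfrak g/G]$ with $\chi\varphi=p$.

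### The regular locus

Let $J\to B$ be the group scheme of regular centralizers. We use two facts from [DG] and [Ng, §§2.2, 2.4].

* For $V\to B$, the Kostant section identifies $B$-morphisms $V\to[\mathfrak g^{\rm reg}/G]$ with $J$-torsors on $V$.
* $J(V)$ is the group of $W$-equivariant maps $f:V\times_B\mathfrak h\to T$ such that, for each root $\gamma$, we have $\gamma(f)=1$ over the reflection hyperplane $H_\gamma$.

The $T$-torsor on $V\times_B\mathfrak h$ induced by a $J$-torsor is the pull-back of the tautological one on $[\widetilde{\mathfrak g}/G]$.

Define a *$W$-structure* on a $T$-torsor $\mathcal P$ over $V\times_B\mathfrak h$ to be the following data:

1. an action of $W$ on $\mathcal P$, compatible with its actions on $T$ and $\mathfrak h$;
2. trivializations $\sigma_\gamma$ of the $\mathbb G_m$-torsors $\gamma(\mathcal P)$ over $V\times_BH_\gamma$, permuted by $W$, with $\sigma_{-\gamma}=\sigma_\gamma^{-1}$.

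We require that the reflection $s_\gamma$ fix the subtorsor $\{\gamma(\tau)=\sigma_\gamma\}$ pointwise.

These objects are equivalent to $J$-torsors. To see this, it suffices to find locally an equivariant section compatible with the $\sigma_\gamma$.

Let $y\in V\times_B\mathfrak h$. Since $G$ is adjoint, the simple roots of the stabilizer $W_y$ form part of a basis of the character lattice. So some $\tau\in\mathcal P_y$ satisfies $\gamma(\tau)=\sigma_\gamma(y)$ for these roots. It is fixed by $W_y$, and hence satisfies the same equation for all roots of $W_y$.

The point $\tau$ extends to an equivariant local section, because $1+\mathfrak m$ is uniquely divisible in a henselian local $\mathbb C$-algebra. An equivariant section $s$ satisfies $\gamma(s)=\pm\sigma_\gamma$ over $H_\gamma$, so the sign remains $+$ near $y$. This proves the equivalence.

Let $\mathcal X^{\rm reg}$ be the smooth locus of $p$. Then $\mathcal Y^{\rm reg}=\mathcal X^{\rm reg}\times_B\mathfrak h$ is open in $\mathcal Y$, with complement of codimension at least two. The line bundles $\mathcal O(\lambda)$ define a $T$-torsor $\mathcal P$ on it. We make three observations.

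* The action of $W$ on $\operatorname{Pic}\mathcal Y^{\rm reg}=H^2(Y,\mathbb Z)$ is its action on $\mathfrak h$. Indeed, for regular $t$, an element $w$ identifies $Y_t$ with $Y_{wt}$ symplectically. By (D1), it sends the class $t$ to $wt$.
* The bundle $\mathcal O(\gamma)$ is trivial on $\mathcal Y^{\rm reg}|_{H_\gamma}$. For a simple root $\alpha$, Lemma 2 and (D2) show that $\mathcal O(-\alpha)$ is represented over $H_\alpha$ by the exceptional divisor of $\mathcal Y|_{H_\alpha}\to\mathcal Y_\alpha|_{H_\alpha}$. This divisor misses $\mathcal Y^{\rm reg}$. The other roots follow by applying $W$.
* All units on $\mathcal Y^{\rm reg}$ and on $\mathcal Y^{\rm reg}|_{H_\gamma}$ are constant, since these are complements of subsets of codimension at least two in normal cones.

Choose $x_0\in X_{\rm reg}\subset\mathcal Y^{\rm reg}$, which is a $W$-fixed point, and choose $\tau_0\in\mathcal P_{x_0}$. By the observations, there is a unique action of $W$ on $\mathcal P$ that fixes $\tau_0$. There are also unique $\sigma_\gamma$ with $\sigma_\gamma(x_0)=\gamma(\tau_0)$.

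The reflection $s_\gamma$ acts on $\{\gamma(\tau)=\sigma_\gamma\}$ through a map $\mathcal Y^{\rm reg}|_{H_\gamma}\to\ker\gamma$. This map is constant and equals $1$ at $x_0$. So we have a $W$-structure, and hence a smooth morphism
$$\varphi:\mathcal X^{\rm reg}\to[\mathfrak g^{\rm reg}/G].$$

Let $E$ be the reflexive extension to $\mathcal X$ of the adjoint bundle. It is a sheaf of Lie algebras, self-dual under the Killing form. We also write $\varphi$ for its tautological section.

Where $E$ is locally free, the Killing form stays nondegenerate, since it is so in codimension one. The $G$-bundle and the morphism $\varphi$ therefore extend over that locus.

Call a point of $\mathcal X$ *good* if, at that point, $\mathcal X$ is smooth, $E$ is locally free, and $\varphi$ is smooth. The good locus is open. We must show that it is all of $\mathcal X$.

### General points of the discriminant

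Let $t\in H_\alpha$ be general, and let $x\in X_t$ be singular. By Proposition 4, Lemma 2 and the $\mathbb C^*$-action, the germ $(X_t,x)$ is $A_1\times\mathbb C^{2n-2}$, and its exceptional curve has class $C_\alpha$.

By Weinstein splitting, an analytic neighbourhood $V$ of $x$ in $\mathcal X$ is the product of a smooth factor with a family
$$x_1x_2+x_3^2=u(b),\qquad b\in B.$$
The period of the symplectic form over the vanishing cycle is a unit times $\sqrt u$. By (D1) it is also the linear function $\alpha^\vee$ on $\mathfrak h$. So $u$ is a reduced local equation of $\Delta$.

This is also the local form of $\chi$ on the centralizer of $t$ in $\mathfrak g$, which is a transversal slice to the orbit of $t$. We obtain a smooth $B$-morphism $\varphi':V\to[\mathfrak g/G]$.

On the component of $V\times_B\mathfrak h$ near $t$, both $\mathcal Y$ and $\varphi'^*\widetilde{\mathfrak g}$ are small resolutions of the product of a threefold node with a smooth factor. After exchanging $x_1$ and $x_2$ if necessary, they coincide. On both, $\mathcal O(\lambda)$ has degree $\langle\lambda,\alpha^\vee\rangle$ on the exceptional curves, so the two $T$-torsors are isomorphic. By $W$-equivariance, they are isomorphic over all of $V^{\rm reg}\times_B\mathfrak h$.

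The difference of the two $J$-torsors on $V^{\rm reg}$ is thus a $W$-structure on the trivial $T$-torsor. It is given by invertible functions, which extend over $V$ by Hartogs' theorem. So the difference extends to a $J$-torsor on $V$, and becomes trivial after shrinking $V$. Hence $\varphi\cong\varphi'$ on $V^{\rm reg}$, and $x$ is good.

### All remaining points

Suppose the bad locus is nonempty, and let $\mathfrak p$ be one of its generic points. Put $m=\dim\mathcal O_{\mathcal X,\mathfrak p}$, and let $U$ be the punctured spectrum of this local ring. All points of $U$ are good.

We have just shown that the image of $\mathfrak p$ in $B$ has codimension $b\ge2$. Also $m\ge b+2\ge4$, since $\mathfrak p\notin\mathcal X^{\rm reg}$.

**(a) $E_{\mathfrak p}$ is maximal Cohen–Macaulay.** Over $U$ we have $\mathcal Y\cong\varphi^*\widetilde{\mathfrak g}$, compatibly with the bundles $\mathcal O(\lambda)$. Indeed, the two spaces agree outside codimension two, and $\mathcal O(\lambda)$ is relatively ample on both when $\lambda$ is strictly dominant.

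By semismallness, the fibre of $\mathcal Y$ over $\mathfrak p$ has dimension at most $(m-b)/2\le m/2-1$. So it has codimension at least $m/2+1$ in the regular scheme $\mathcal Y\times_{\mathcal X}\operatorname{Spec}\mathcal O_{\mathfrak p}$. For dominant $\lambda$, the bundle $\mathcal O(\lambda)$ has no higher cohomology on this scheme. Removing the fibre gives
$$H^i(\mathcal Y_U,\mathcal O(\lambda))=0\quad\text{for }0<i\le(m-1)/2.$$

Pull back Lemma 5, with $V=\mathfrak g$, along the flat map $\varphi|_U$. We get $H^i(U,E)=0$ in the same range. Since $\mathcal X$ is Gorenstein and $E$ is self-dual, local duality pairs $H^i(U,E)$ with $H^{m-1-i}(U,E)$. Thus
$$H^i(U,E)=0\quad\text{for }0<i<m-1,$$
which proves (a).

**(b) $\mathcal X$ is smooth at $\mathfrak p$.** On $\mathfrak g$, the sequence
$$0\to\mathcal O^\ell\to\mathfrak g\otimes\mathcal O\xrightarrow{\operatorname{ad}}\mathfrak g\otimes\mathcal O\xrightarrow{d\chi}\mathcal O^\ell$$
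is exact, where the first map is given by the gradients of the basic invariants (Kostant, Dixmier [Di]).

Since $\varphi$ is smooth on $U$, the maps $d\chi:E\to\mathcal O^\ell$ and $dp:T_{\mathcal X}\to\mathcal O^\ell$ have the same image $\mathcal I$ there. So on $U$ we have exact sequences
$$0\to\mathcal O^\ell\to E\xrightarrow{\operatorname{ad}\varphi}E\to\mathcal I\to0,\qquad 0\to T_{\mathcal X/B}\to T_{\mathcal X}\to\mathcal I\to0.\tag8$$
By (1), $T_{\mathcal X/B}$ has depth at least $m-1\ge3$. Hence $H^1(U,T_{\mathcal X/B})=0$.

If $m=4$, then (b) follows from (3). If $m\ge5$, then (a) and the first sequence in (8) give $H^1(U,\mathcal I)=0$. The second sequence then gives $H^1(U,T_{\mathcal X})=0$. This last group is the cokernel at $\mathfrak p$ of the Jacobian matrix of the complete intersection $\mathcal X$. So (b) holds.

By (a), (b) and the Auslander–Buchsbaum formula, $E_{\mathfrak p}$ is free.

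**(c) $\varphi$ is smooth at $\mathfrak p$.** The complex of free modules $0\to\mathcal O^\ell\to E\to E$ is exact on $U$. By the acyclicity lemma it is exact at $\mathfrak p$. So $\operatorname{coker}(\operatorname{ad}\varphi)_{\mathfrak p}$ has depth at least $m-2\ge2$, and therefore equals $H^0(U,\mathcal I)$.

Since $H^1(U,T_{\mathcal X/B})=0$, the second sequence in (8) shows that
$$d\varphi:T_{\mathcal X,\mathfrak p}\to\operatorname{coker}(\operatorname{ad}\varphi)_{\mathfrak p}$$
is surjective. This says exactly that $\varphi$ is smooth at $\mathfrak p$.

Thus $\mathfrak p$ is good, a contradiction. So $\varphi:\mathcal X\to[\mathfrak g/G]$ is defined and smooth everywhere.

### Conclusion

Trivialize the $G$-bundle near the vertex, and put $e=\varphi(0)\in\mathcal N$. Near $e$, the space $\mathfrak g$ is the product of $S_e$ with a germ of the orbit, compatibly with $\chi$. Smoothness of $\varphi$ means that the resulting map $(\mathcal X,0)\to(S_e,e)$ is a submersion over $B$. Taking fibres over $0\in B$, we find that $(X,0)$ is the product of $(X(\mathfrak g,e),e)$ with a smooth germ.

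This completes the induction. Conversely, $X(\mathfrak g,e)$ is a complete intersection because it is a fibre of the flat map $S_e\to B$. Theorem A is proved. ∎

## 7. Proof of Corollary B

The embedding codimension of $X(\mathfrak g,e)$ at $e$ is the corank of $d\chi_e$. It is additive over simple factors, so we may assume that $\mathfrak g$ is simple and that the corank is one. Subregular elements give the Du Val singularities.

**Classical types.** Let $q$ be the size of the largest Jordan block of $e$. The gradients of the trace invariants at $e$ are powers of $e$. The rank of $d\chi_e$ is therefore:

* $q-1$ for $\mathfrak{sl}_m$;
* $\lfloor q/2\rfloor$ for $\mathfrak{sp}_{2m}$ and $\mathfrak{so}_{2m+1}$;
* at most $\lfloor q/2\rfloor$ for $\mathfrak{so}_{2m}$, plus one from the Pfaffian if $e$ has only two blocks.

Take $m\ge3$ for $\mathfrak{so}_{2m+1}$ and $m\ge4$ for $\mathfrak{so}_{2m}$. Then corank one forces $e$ to be subregular, or of type $[2m-2,1,1]$ in $\mathfrak{sp}_{2m}$, or of type $[4,4]$ in $\mathfrak{so}_8$. The last case is equivalent under triality to $[5,1,1,1]$, which has corank two. So the only further examples are the $X_m$.

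**Types $F_4$, $E_6$, $E_7$, $E_8$.** Every orbit that is neither regular nor subregular lies in the closure of the orbit listed below [CM]. Let $h$ be the semisimple element of an $\mathfrak{sl}_2$-triple for $e$. The gradient at $e$ of an invariant of degree $j+1$ lies in the $2j$-eigenspace of $\operatorname{ad}h$.

| $\mathfrak g$ | orbit | largest eigenvalue of $\operatorname{ad}h$ | two largest exponents $j$ |
|---|---|---|---|
| $F_4$ | $F_4(a_2)$ | 10 | 7, 11 |
| $E_6$ | $D_5$ | 14 | 8, 11 |
| $E_7$ | $E_7(a_2)$ | 22 | 13, 17 |
| $E_8$ | $E_8(a_2)$ | 38 | 23, 29 |

In each row, two gradients vanish on the orbit closure. So the corank there is at least two.

**Type $G_2$.** The zero orbit has corank two. The orbits of dimensions $8$ and $6$ give hypersurfaces [LNS]. The first is four-dimensional, so it is one of the $X_m$ by [Ya]. The second is $\widehat X$. ∎

## References

* [Be] A. Beauville, *Symplectic singularities*, Invent. Math. 139 (2000).
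* [Bez] R. Bezrukavnikov, *Quasi-exceptional sets and equivariant coherent sheaves on the nilpotent cone*, Represent. Theory 7 (2003).
* [Br] B. Broer, *Line bundles on the cotangent bundle of the flag variety*, Invent. Math. 113 (1993).
* [CM] D. Collingwood, W. McGovern, *Nilpotent orbits in semisimple Lie algebras*, Van Nostrand Reinhold, 1993.
* [DG] R. Donagi, D. Gaitsgory, *The gerbe of Higgs bundles*, Transform. Groups 7 (2002).
* [Di] J. Dixmier, *Champs de vecteurs adjoints sur les groupes et algèbres de Lie semi-simples*, J. reine angew. Math. 309 (1979).
* [Ka] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. reine angew. Math. 600 (2006).
* [LNS] M. Lehn, Y. Namikawa, Ch. Sorger, *Slodowy slices and universal Poisson deformations*, Compos. Math. 148 (2012).
* [LNSvS] M. Lehn, Y. Namikawa, Ch. Sorger, D. van Straten, *On symplectic hypersurfaces*, Adv. Stud. Pure Math. 70 (2016).
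* [N1] Y. Namikawa, *Poisson deformations of affine symplectic varieties*, Duke Math. J. 156 (2011).
* [N2] Y. Namikawa, *Poisson deformations of affine symplectic varieties II*, Kyoto J. Math. 50 (2010).
* [N3] Y. Namikawa, *On the structure of homogeneous symplectic varieties of complete intersection*, Invent. Math. 193 (2013).
* [N4] Y. Namikawa, *Poisson deformations and birational geometry*, J. Math. Sci. Univ. Tokyo 22 (2015).
* [N5] Y. Namikawa, *A characterization of nilpotent orbit closures among symplectic singularities*, Math. Ann. 370 (2018); Part II, arXiv, July 2017.
* [Ng] B. C. Ngô, *Le lemme fondamental pour les algèbres de Lie*, Publ. Math. IHÉS 111 (2010).
* [OSWW] G. Occhetta, L. Solá Conde, K. Watanabe, J. Wiśniewski, *Fano manifolds whose elementary contractions are smooth $\mathbb P^1$-fibrations*, Ann. Sc. Norm. Super. Pisa 17 (2017).
* [Sl] P. Slodowy, *Simple singularities and simple algebraic groups*, Lecture Notes in Math. 815, 1980.
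* [Ta] S. Takayama, *Local simple connectedness of resolutions of log-terminal singularities*, Internat. J. Math. 14 (2003).
* [XZ] C. Xu, Z. Zhuang, *Stable degeneration, non-degenerate forms, and Kaledin's conjecture*, with an appendix by H. Guenancia, arXiv:2606.02401.
* [Ya] R. Yamagishi, *Four-dimensional conical symplectic hypersurfaces*, arXiv:1908.00684.
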